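# Exact regeneration of word length for random walks on acylindrically hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the word length of a non-elementary random walk with finite first moment on an acylindrically hyperbolic group is exactly a sum of i.i.d. integers plus a boundary term. For every finite generating set, this gives central and local limit theorems under a second moment, the optimal Berry–Esseen bound under a third moment, and analyticity of the drift. We also prove exponential decay below the drift without moment assumptions. In mapping class groups, we improve the geodesic tracking rate under a $p$-th moment from $o(n^{1/p})$ to $o(n^{1/(2p)})$.

## 1. Introduction

Let $G$ be a group with an arbitrary finite symmetric generating set, word metric $d$ and word length $|\cdot|$. We assume throughout:

- $G$ acts acylindrically on a geodesic hyperbolic space $(X,d_X)$. That is, for each $r$ there are $L,N$ such that any two points at distance at least $L$ are both moved at most $r$ by no more than $N$ elements.
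- $\mu$ is a *non-elementary* probability measure on $G$. That is, the semigroup generated by its support contains two independent loxodromic elements.

This covers every finitely generated acylindrically hyperbolic group when $\operatorname{supp}\mu$ generates it as a semigroup. It also covers all non-elementary measures on mapping class groups, which act on curve graphs [MM1, Bow].

Let $Z_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$. Its drift is $\lambda=\lim \mathbb E|Z_n|/n\in(0,\infty]$. Moments of $\mu$ refer to word length.

### Previous results

For word metrics on mapping class groups, and more generally on hierarchically hyperbolic groups, Choi [C1] proved:

1. exponential decay of $\mathbb P(|Z_n|\le\lambda'n)$ for all $\lambda'<\lambda$;
2. the central limit theorem (CLT) and the law of the iterated logarithm under a second moment;
3. geodesic tracking at rate $o(n^{1/p})$ under a $p$-th moment, and at rate $O(\log n)$ under an exponential moment.

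His proofs use weak contraction in the Cayley graph, which is not available in our generality. He obtains the tracking rate $o(n^{1/(2p)})$ in spaces with strongly contracting isometries. In hyperbolic spaces, the first result is due to Gouëzel [G2] and the CLT to Benoist–Quint [BQ]. For large deviation principles see also [BMSS, Cor].

For word metrics on general acylindrically hyperbolic groups, Mathieu–Sisto [MS] proved the CLT, deviation inequalities and differentiability of the drift, assuming an exponential moment. Related results are in [CCHR, C2]. Analyticity of the drift is known for surface groups [HMM] and hyperbolic groups [G1]. I know of no earlier local limit theorem or Berry–Esseen bound for word length on non-hyperbolic mapping class groups, even for simple random walk.

### New results

**Theorem A.** Suppose that $\mu$ has finite second moment.

**(a)** There is $\sigma\ge0$ such that $(|Z_n|-\lambda n)/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2)$, and almost surely
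$$\limsup_{n\to\infty}\frac{|Z_n|-\lambda n}{\sqrt{2n\log\log n}}=\sigma .$$
If $\sigma=0$, the sequence $|Z_n|-\lambda n$ is tight. If $\mu^{*r}(1)>0$ for some $r\ge1$, then $\sigma>0$.

**(b)** Suppose $\sigma>0$, and let $\varphi_n$ be the density of $\mathcal N(\lambda n,\sigma^2n)$. There is a function $\chi:\mathbb Z^2\to[0,\infty)$, periodic in both variables and with mean $1$ in the second, such that
$$\sup_{m\in\mathbb Z}\big|\mathbb P(|Z_n|=m)-\chi(n,m)\varphi_n(m)\big|=o(n^{-1/2}).$$

**(c)** If moreover $\mu$ has finite third moment, then
$$\sum_{m\in\mathbb Z}\big|\mathbb P(|Z_n|=m)-\chi(n,m)\varphi_n(m)\big|=O(n^{-1/2}).$$
Consequently, with $\Phi$ the standard normal distribution function,
$$\sup_x\big|\mathbb P(|Z_n|\le\lambda n+x\sigma\sqrt n)-\Phi(x)\big|=O(n^{-1/2}).$$

The last rate is optimal, because by (b) there are atoms of order $n^{-1/2}$. The factor $\chi$ is necessary: simple random walk on a free group has $|Z_n|\equiv n \pmod 2$.

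**Theorem B.** With no moment assumption, $\mathbb P(|Z_n|\le\lambda'n)$ decays exponentially for every $0<\lambda'<\lambda$.

**Theorem C.** Suppose that $\mu$ has finite $p$-th moment.

**(a)** If $p\ge1$, then almost surely there is a word geodesic ray $\gamma$ with $d(Z_n,\gamma)=o(n^{1/p})$.

**(b)** Let $G$ be the mapping class group of an orientable finite-type surface of complexity at least $2$, and let $X$ be its curve graph. Then, for any $p>0$, almost surely there is a word geodesic ray $\gamma$ with $d(Z_n,\gamma)=o(n^{1/(2p)})$.

Theorems A(a), B and C(a) extend Choi's theorems to all finitely generated acylindrically hyperbolic groups, for $p\ge1$ in the case of tracking. Theorem A(a) weakens the exponential moment of [MS] to a second moment. Theorems A(b), A(c) and C(b) strengthen Choi's conclusions for mapping class groups themselves.

The main tool is an exact decomposition. A *word* $w$ is a finite sequence of elements of $\operatorname{supp}\mu$, its *letters*. We write $t(w)$ for the number of letters, $\|w\|$ for the sum of $1+|g|$ over the letters $g$, and $\mu(w)$ for the product of their probabilities. A word also stands for its product in $G$, so $|w|\le\|w\|$.

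**Theorem D.** Suppose that $\mu$ has finite first moment. Almost surely the step sequence splits into independent nonempty words $U,B_1,B_2,\dots$, with the $B_i$ identically distributed, such that the following hold.

1. There is an integer-valued function $\ell$ with $|\ell(b)|\le\|b\|$ and the following property. If the first $n$ steps form the word $UB_1\cdots B_kv$, with $v$ a prefix of $B_{k+1}$, then
$$|Z_n|=\ell(B_1)+\dots+\ell(B_k)+|Uv|. \tag{1}$$
2. In this situation every word geodesic from $1$ to $Z_n$ passes within a constant $R$ of $UB_1\cdots B_j$, for all $0\le j\le k$.
3. If $\mu$ has a finite $p$-th moment with $p\ge1$, or an exponential moment, then so does $\|B_1\|$. If $\mu$ has finite second moment, then $\mathbb E\|U\|<\infty$.

**Corollary E.** On the simplex of non-elementary measures with a given finite support, $\lambda$ and $\sigma^2$ are real analytic.

### Method and credit

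Section 2 cuts the walk into independent aligned blocks, using a version of Gouëzel's pivotal times [G2, C1]. Independent aligned blocks also appear in [HMM, P]. Section 3 finds bounded balls that word geodesics must cross. It rests on the divergence argument of [S, MS], also used in [GS, DY].

Distances between these balls multiply as $(\min,+)$ matrices. Up to additive constants there are only finitely many such matrices, and returns to a recurrent one give (1). Regeneration for products of such matrices is familiar from queueing theory [Mai]. Passing from regeneration to a Berry–Esseen bound through a bivariate local theorem follows an idea of Bolthausen [Bol].

Unless otherwise specified, $C$ and $c$ are positive constants that may change from line to line.

## 2. Independent aligned blocks

Sections 2–4 make no moment assumption.

Fix $o\in X$, and rescale $X$ so that $d_X(go,g'o)\le d(g,g')$. Write $(x,y)_w$ for the Gromov product in $X$. Choose $\delta>0$ such that
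$$(x,z)_w\ge\min\{(x,y)_w,(y,z)_w\}-\delta,\qquad d_X(w,[x,y])\le(x,y)_w+\delta. \tag{2}$$

There is $K$ with the following property. For every $L$ there is a set $S$ of $2^{20}+1$ words, all permutations of one another, with
$$d_X(o,so)\ge L,\qquad (s^{\epsilon}o,s'^{\epsilon'}o)_o\le K-\delta$$
for all distinct $(s,\epsilon),(s',\epsilon')\in S\times\{\pm1\}$.

Indeed, by ping-pong there are words $u,v$ that freely generate a free group with quasi-isometrically embedded orbit. Take the words $(u^ivu^{N-i})^j$ for $1\le i\le N=2^{20}+1$, with $j$ large. The relevant Gromov products in the free group are at most $N+1$. By the Morse lemma they are bounded in $X$ independently of $j$.

By (2), for each $z\in X$ and each sign $\epsilon$,
$$(z,s^\epsilon o)_o>K\quad\text{for at most one }s\in S. \tag{3}$$

Put $K_1=K+3\delta$ and $\rho=K_1+4\delta+1$. Fix $L\ge100\rho$ so large that any two points at distance at least $L/2$ are both moved at most $2\rho+2$ by only finitely many elements. Fix the corresponding $S$, and let $n_0$ be the number of letters in each of its words.

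Divide the steps into *slots* of $2n_0$ letters. A slot is *Schottky* if it equals $ab$ with $a,b\in S$. The step sequence then reads
$$w_0\,a_1b_1w_1\,a_2b_2w_2\cdots,$$
where each $w_i$ is a possibly empty string of non-Schottky slots. All these words are independent. The $w_i$ are identically distributed, and the $a_i,b_i$ are uniform on $S$.

Each $a_i$ or $b_i$ defines a *segment* $(x,y)$, whose start $x$ and end $y$ are the points $Z_no$ just before and just after it. A point $z$ is *behind* the segment if $(z,y)_x\le K$, and *ahead* of it if $(x,z)_y\le K$. Let $z_i$ be the start of $a_{i+1}$.

We maintain a stack of segments, initially empty, some of which are marked *hidden*. In round $i\ge1$ we ask two questions.

1. Is the start of the top segment behind $a_i$? If the stack is empty, use $o$ instead.
2. Is $z_i$ ahead of $b_i$?

If both answers are yes, push $a_i$ marked hidden, and then push $b_i$ unmarked. Otherwise the round *fails*, and we repeat the following until we stop:

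> Remove unmarked segments from the top. Stop if the stack is empty. Otherwise unmark the top segment, ask whether $z_i$ is ahead of it, and stop if the answer is yes.

By induction, if the stack is nonempty after round $i$, then:

- the top segment is unmarked and $z_i$ is ahead of it;
- $o$ is behind the bottom segment;
- for adjacent segments, the start of the lower is behind the upper, and the start of the upper is ahead of the lower.

Call round $i$ *permanent* if $a_i$ is pushed and stays hidden forever.

**Lemma 2.1.** Let $i\ge0$ and $j\ge1$. Given all the $w_l$, the probability that at most $j/2$ of the rounds $i+1,\dots,i+j$ are permanent is at most $2\cdot4^{-j}$.

*Proof.* Condition on the $w_l$, and reveal the other words as follows. After the two opening questions of a round, reveal its $b$-word, and also its $a$-word if the round fails. Reveal a hidden word just after the question that accompanies its unmarking.

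No hidden word occurs later in time than the top segment. So, by (3), each question asks whether one word avoids a set of at most one value, and this set is determined by the revealed words. Inductively, given the history, the unrevealed words are independent, each uniform on $S$ or on $S$ minus one element. Each answer is therefore no with conditional probability at most $2^{-20}$.

Let $H_i$ be the number of hidden segments after round $i$. Let $F$ be the number of negative answers in rounds $i+1,\dots,i+j$. These rounds contain at most $F$ failures and at most $F$ unmarkings, so $H_{i+j}-H_i\ge j-2F$.

Each round has at most two positive answers. Thus, if $F\ge j/4$, at least $j/4$ of the first $3j$ answers from round $i+1$ on are negative. Hence
$$\mathbb P\big(H_{i+j}-H_i\le j/2\mid(w_l)\big)\le2^{3j}2^{-5j}=4^{-j}.$$

Hidden segments are unmarked from the top down. So if $H_{i+j'}-H_i>j/2$ for all $j'\ge j$, more than $j/2$ of our rounds are permanent. Sum the bound over $j'\ge j$. ∎

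Cut the step sequence between $a_i$ and $b_i$ for every permanent $i$. Call the resulting words $W_0,W_1,\dots$.

**Lemma 2.2.** The $W_i$ are independent. There is a set $\mathcal C$, depending only on $S$ and $\operatorname{supp}\mu$, such that $\mathbb P(W_i=w)=\mu(w)1_{\mathcal C}(w)$ for $i\ge1$. The variables $t(W_i)$ have exponential moments. The variables $\|W_i\|$ have a $p$-th or exponential moment whenever $\mu$ does.

*Proof.* Call a time $n\equiv n_0\pmod{2n_0}$ a *candidate* if the last $n_0$ letters form a word of $S$, and question 1 would be answered yes were the slot completed to a Schottky slot. This depends only on the first $n$ steps.

While $b_i$ is on the stack, nothing below it is consulted. Moreover, $a_i$ is unmarked exactly when $b_i$ is removed. So $n$ is a cut if and only if it is a candidate and $(g_{n+1},g_{n+2},\dots)$ lies in a fixed set $\mathcal A$. This set consists of the sequences that begin with some $b\in S$ which passes question 2 and is never removed. Cuts exist, so $\mathbb P(\mathcal A)>0$.

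At a permanent round, the earlier permanent rounds are exactly those whose $a$-words are currently hidden. Let $\mathcal C_0$ be the set of words that end at a candidate with no hidden segment on the stack. Let $\mathcal C$ be the set of words $b\cdots a$ such that, when the procedure is started from $b$:

- $b$ passes question 2 and is not removed;
- the word ends at a candidate with no hidden segment above $b$.

For $u_0\in\mathcal C_0$ and $u_1,\dots,u_k\in\mathcal C$, the event $\{W_0=u_0,\dots,W_k=u_k\}$ says exactly that the steps begin with $u_0\cdots u_k$ and continue in $\mathcal A$. Its probability is $\mathbb P(\mathcal A)\prod_i\mu(u_i)$. This proves the first two assertions.

By Lemma 2.1, the index of the second permanent round has an exponential tail, uniformly given the $w_l$. So for increasing $f\ge0$,
$$\mathbb E f(\|W_0\|+\|W_1\|)\le C\sum_j4^{-j}\,\mathbb E f\Big(\sum_{i\le j}(\|w_i\|+C)\Big).$$
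The same holds with $t$ in place of $\|\cdot\|$. Each $w_i$ consists of a geometric number of independent non-Schottky slots. Take $f(x)=x^p$, or $f(x)=e^{\epsilon x}$ with $\epsilon$ small. ∎

Put $P_0=1$, $P_i=W_0\cdots W_{i-1}\in G$, and $x_i=P_io$.

**Lemma 2.3.** We have $d_X(x_i,x_{i+1})\ge L/2$, and $(x_i,x_l)_{x_j}\le K_1$ for $i<j<l$.

*Proof.* Let $(y_j,y_j')$, $1\le j\le r$, be the segments on the stack after some round, and put $y_0=o$. For $1\le j<r$, the stack properties give
$$(y_{j-1},y_j')_{y_j}\le K,\qquad (y_j',y_{j+1})_{y_j}\ge L-K.$$
Hence $d_X(y_j,y_{j+1})\ge L-K$, and by (2), $(y_{j-1},y_{j+1})_{y_j}\le K+\delta$.

We claim that $(y_i,y_{j+1})_{y_j}\le K+2\delta$ for $i<j$. For $i<j-1$, the claim at $j-1$ gives $(y_i,y_{j-1})_{y_j}\ge L-2K-2\delta$, and then (2) gives the claim at $j$. This also shows that $d_X(y_i,y_j)\ge L/2$ whenever $i<j$ and $j\ge2$.

The symmetric induction gives $(y_{j+1},y_l)_{y_j}\ge L-2K-2\delta$ for $1\le j<l$. One more application of (2) yields $(y_i,y_l)_{y_j}\le K_1$.

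Finally, $x_1,x_2,\dots$ are starts of $b$-segments that stay on the stack forever. ∎

## 3. Balls that word geodesics must cross

Fix $N$ and define the height $h(x)=(x,x_N)_o$ on $X$. Write $h(g)=h(go)$. Heights are $1$-Lipschitz on $X$ and on $G$. By Lemma 2.3, the numbers $h_i=h(x_i)$, $0\le i\le N$, satisfy
$$d_X(o,x_i)-K_1\le h_i\le d_X(o,x_i),\qquad h_{i+1}-h_i\ge L/3. \tag{4}$$
In particular $|P_N|\ge N$, which together with Lemma 2.2 shows that $\lambda>0$.

Let $\gamma$ be a word geodesic from $y$ to $z$. Whenever $h(y)\le h_i\le h(z)$, put
$$\tau_i=\min\{\tau:h(\gamma(\tau))\ge h_i\},\qquad q_i=\gamma(\tau_i),\qquad D_i=d(q_i,P_i),$$
where $\tau$ ranges over integers. Then $h_i\le h(q_i)\le h_i+1$.

**Lemma 3.1.** Every geodesic $[q_io,q_{i+1}o]$ passes within $\rho$ of $x_i$ and of $x_{i+1}$. For each $Q$ there is a deterministic $R(Q)$ such that
$$\tau_{i+1}-\tau_i\le Q\ \text{ and }\ |W_i|\le Q\quad\Longrightarrow\quad D_i\le R(Q).$$

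*Proof.* Let $u=q_io$, $v=q_{i+1}o$ and $j\in\{i,i+1\}$. Since $h(v)>h(u)+\delta$, (2) gives
$$(u,v)_o\le h(u)+\delta,\quad (u,x_j)_o\ge h(u)-1-\delta,\quad (v,x_j)_o\ge h_j-\delta.$$
Therefore
$$(u,v)_{x_j}=d_X(o,x_j)+(u,v)_o-(u,x_j)_o-(v,x_j)_o\le K_1+3\delta+1.$$
This proves the first assertion.

For each $g$ with $|g|\le Q$, fix a geodesic $[o,go]$ and a finite $1$-net in it. Let $F$ be the union of these nets, a finite set. Put $f=q_i^{-1}P_i$. Under the hypotheses, both $fo$ and $fW_io$ lie within $\rho+1$ of $F$.

There are finitely many choices for the group element $W_i$ and for the two points of $F$. If $f$ and $f'$ correspond to the same choice, then $f^{-1}f'$ moves both $o$ and $W_io$ by at most $2\rho+2$. By the choice of $L$, the element $f$ lies in a finite set depending only on $Q$. ∎

Let $A\ge2$. Call $k\ge1$ *$A$-tame* if
$$\sum_{i=k-j}^{k-1}\|W_i\|\le Aj\quad(1\le j\le k), \tag{5}$$
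and
$$\sum_{i=k}^{k+j-1}\|W_i\|\le Aj,\qquad \|W_{k+j-1}\|\le A+j\quad(j\ge1). \tag{6}$$

**Lemma 3.2.** For each $A$ there is an integer $R\ge1$ with the following property. Let $k$ be $A$-tame, let $0\le a\le k$ and $b\ge0$, and suppose that
$$d(y,P_{k-a})\le A+a,\qquad d(z,P_{k+b})\le A+b.$$
Then every word geodesic from $y$ to $z$ passes within $R$ of $P_k$.

By (6), the point $z$ may be any position of the walk at or after the cut $P_k$.

*Proof.* If $a\le A$, then $d(y,P_k)\le2A+A^2$. The case $b\le A$ is the same. So assume $a,b>A$.

Put $a'=\lceil a/2\rceil$, $b'=\lceil b/2\rceil$ and $N=k+b$. By (4),
$$h(y)\le h_{k-a}+2a\le h_{k-a'},\qquad h(z)\ge h_{k+b}-2b\ge h_{k+b'}.$$
So $q_i$ is defined for $k-a'\le i\le k+b'$. Also $d(y,P_k)\le4Aa'$ and $d(z,P_k)\le4Ab'$.

Let $R_0=R(16A)$. We may assume $D_k>R_0$. Let $\alpha\in[1,a']$ be least with $D_{k-\alpha}\le R_0$, and put $y'=q_{k-\alpha}$. If there is no such $\alpha$, put $\alpha=a'$ and $y'=y$. Define $\beta$ and $z'$ in the same way on the other side. In all cases,
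$$d(y',P_k)\le R_0+4A\alpha,\qquad d(z',P_k)\le R_0+4A\beta.$$
Put $s=\alpha+\beta$. Since $\gamma$ is a geodesic,
$$\tau_{k+\beta}-\tau_{k-\alpha}\le d(y',z')\le2R_0+4As.$$

By tameness, at least half of the $s$ indices $i\in[k-\alpha,k+\beta)$ have $|W_i|\le2A$. Every index in this interval, except possibly the first, has $D_i>R_0$. Lemma 3.1 gives
$$\tau_{k+\beta}-\tau_{k-\alpha}\ge16A(s/2-1).$$
Thus $4As\le2R_0+16A$, and $d(y',P_k)\le3R_0+16A$. ∎

## 4. Proof of Theorem B

Put $\bar t=\mathbb E\,t(W_1)$.

**Lemma 4.1.** Let $0<\kappa<\bar t\lambda$ and $R>0$. Almost surely there is $j\ge1$ such that
$$|W_1\cdots W_l|>\kappa l+2R\quad\text{for all }j\le l<2j. \tag{7}$$

*Proof.* If $\mu$ has finite first moment, Kingman's theorem gives $|W_1\cdots W_l|/l\to\bar t\lambda$ almost surely, which suffices.

Otherwise we use a truncated-mean argument of the kind introduced by Kesten and Erickson. Let $\xi_i=|W_i|\ge1$ and $\xi=\xi_1$.

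First, $\mathbb E\xi=\infty$. To see this, fix $g_0\in\operatorname{supp}\mu$. For all but finitely many $g\in\operatorname{supp}\mu$, the slot $w=gg_0\cdots g_0$ is not Schottky. By (3), $bwa\in\mathcal C$ for suitable $a,b\in S$. This word has probability $c\mu(g)$, and $|bwa|\ge|g|-C$.

The function $\psi(x)=x/\mathbb E\min(\xi,x)$ is continuous, nondecreasing, unbounded and $o(x)$, and $\psi(1)=1$. The variables $\min(\xi,x)/\mathbb E\min(\xi,x)$ have mean $1$, tend to $0$ as $x\to\infty$, and are dominated by $\psi(\xi)$. By dominated convergence, $\mathbb E\psi(\xi)=\infty$.

Fix $\epsilon\in(0,1)$ and choose $r_j$ with $\psi(r_j)=j/\epsilon$. Then $r_j/j\to\infty$ and $\sum_j\mathbb P(\xi>r_j)=\infty$. Choose $j_0$ such that $r_j/2>2\kappa j+2R$ for $j\ge j_0$. By Borel–Cantelli there is a first $J\ge j_0$ with $\xi_J>r_J$.

Given $J=j$, each other $\xi_l$ is stochastically dominated by $\xi$. Markov's inequality gives
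$$\mathbb P\Big(\sum_{1\le l<2j,\ l\ne j}\xi_l>r_j/2\ \Big|\ J=j\Big)\le\frac{4j\,\mathbb E\min(\xi,r_j)}{r_j}=4\epsilon.$$
Outside this event, (7) holds by the triangle inequality. Let $\epsilon\to0$. ∎

**Lemma 4.2.** If $0<\kappa_0<\bar t\lambda$, then $\mathbb P(|P_k|\le\kappa_0k)$ decays exponentially.

*Proof.* Choose $\kappa\in(\kappa_0,\bar t\lambda)$ and $\eta>0$ with $\kappa_0/\kappa+8\eta\le1$. Choose $Q\ge\kappa_0/\eta$ with $\mathbb P(|W_1|>Q)<\eta$, and put $R=R(Q)$.

Choose $J$ such that, with probability greater than $1-\eta$, (7) holds for some $j\le J$. Call $i\ge1$ *fast* if $(W_i,W_{i+1},\dots)$ has this property. These events are independent along each residue class modulo $2J$.

By Hoeffding's inequality, outside an event of exponentially small probability, at most $\eta k$ indices $i<k$ are not fast, and at most $\eta k$ have $|W_i|>Q$. We show that for large $k$ these two facts exclude $|P_k|\le\kappa_0k$.

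Suppose otherwise. Take a geodesic from $1$ to $P_k$, and use heights with $N=k$. At most $\eta k$ indices have $\tau_{i+1}-\tau_i>Q$. By Lemma 3.1, at most $2\eta k$ indices $i<k$ have $D_i>R$. So the costs
$$e_i=\tau_{i+1}-\tau_i+3\kappa\,1_{D_i>R}\qquad(0\le i<k)$$
sum to at most $(\kappa_0+6\kappa\eta)k$.

Consider the indices $i$ that begin an interval $[i,i+l)\subset[0,k)$ of total cost greater than $\kappa l$. Choosing such intervals greedily from the left covers these indices by disjoint intervals. So there are at most $(\kappa_0/\kappa+6\eta)k$ of them.

For large $k$ there is therefore a fast index $i\le k-2J$ with
$$e_i+\dots+e_{i+l-1}\le\kappa l\qquad(1\le l\le2J).$$
Taking $l=1$ shows that $D_i\le R$. For each $j\le J$, the inequality at $2j$ shows that $D_{i+l}\le R$ for some $l\in[j,2j)$. For this $l$,
$$d(P_i,P_{i+l})\le\tau_{i+l}-\tau_i+2R\le\kappa l+2R.$$
So $i$ is not fast, a contradiction. ∎

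We now pass to deterministic times. Any word of $n$ letters can be extended to end at a candidate: complete its slot with a fixed letter, and append a suitable word of $S$. The walk follows this extension and continues in $\mathcal A$ with conditional probability at least some $c>0$. In that case there is $k$ with
$$t(W_0\cdots W_{k-1})\ge n,\qquad |P_k|\le|Z_n|+C.$$

Choose $\kappa_0\in(\bar t\lambda',\bar t\lambda)$ and put $k_n=\lceil(\lambda'n+C)/\kappa_0\rceil$. Then
$$c\,\mathbb P(|Z_n|\le\lambda'n)\le\mathbb P\big(t(W_0\cdots W_{k_n-1})\ge n\big)+\sum_{k\ge k_n}\mathbb P(|P_k|\le\kappa_0k).$$
The first term decays exponentially by Lemma 2.2, since $\lim\bar tk_n/n<1$. The second does so by Lemma 4.2. This proves Theorem B. ∎

## 5. Proofs of Theorem D and Corollary E

Assume that $\mu$ has finite first moment. We merge blocks in three steps. A merged block is always considered together with its subdivision into earlier blocks.

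We use the following classical fact [Gut, Chapter 3, Theorem 3.1]. Let $\nu$ be the first time that a random walk with i.i.d. increments of positive mean becomes positive. If the negative part of the increments has finite $p$-th moment, $p\ge1$, then so does $\nu$. The same holds for exponential moments, by Chernoff's bound.

### Step 1: controlling the past

Choose an integer $A_1\ge1$ with $\mathbb E(\|W_1\|-A_1)^+<1$. Put $\zeta_i=1-(\|W_i\|-A_1)^+$. These are integers at most $1$, with positive mean for $i\ge1$.

Keep the cuts $k$ at which $\zeta_0+\dots+\zeta_{k-1}$ first reaches the levels $1,2,\dots$. By the strong Markov property this gives independent words $Y_0,Y_1,\dots$, identically distributed from $Y_1$ on.

At a kept cut, every sum $\zeta_{k-j}+\dots+\zeta_{k-1}$ is positive. So (5) holds with $A=A_1+1$. In particular $\|Y_1\|$ is at most $A_1+1$ times a first passage time, and it inherits the moments of $\mu$. So does $\|Y_0\|$, because $Y_0$ consists of $W_0$ followed by $1-\zeta_0$ independent copies of $Y_1$.

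### Step 2: controlling the future

Choose an integer $A_2\ge1$ with $\mathbb E(\|Y_1\|-A_2)^+<1$, and put
$$\Sigma_r=\sum_{i=1}^r\big(1-(\|Y_i\|-A_2)^+\big).$$
For $r\ge0$, keep the cut after $Y_r$ if $\Sigma_j>\Sigma_r$ for all $j>r$.

The walk $\Sigma$ tends to infinity and its upward steps have size one. So the kept indices are its last visits to the levels $\min\Sigma,\ \min\Sigma+1,\dots$. In particular $\pi_0=\mathbb P(\Sigma_j>0\text{ for all }j\ge1)$ is positive. Call the resulting words $V_0,V_1,\dots$, and let $\nu$ be the first passage time of $\Sigma$ to $1$.

Two indices $r<r'$ are consecutive kept indices exactly when $r'$ is kept and
$$\Sigma_{r'}=\Sigma_r+1,\qquad \Sigma_j\ge\Sigma_{r'}\quad(r<j\le r').$$
The displayed condition says that the reversed string $Y_{r'},\dots,Y_{r+1}$ first reaches level $1$ at its last term. Likewise, $r$ is the first kept index exactly when it is kept and the reversed string $Y_r,\dots,Y_1$ never reaches level $1$.

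Thus, as in Lemma 2.2, the probability of prescribed values of $V_0,\dots,V_k$ is $\pi_0$ times the product of the probabilities of their $Y$-blocks. So the $V_i$ are independent, and for $i\ge1$ they have the law of $Y_\nu\cdots Y_1$.

Since $\sum_{i=1}^\nu\|Y_i\|\le(A_2+1)\nu$, the variable $\|V_1\|$ inherits the moments of $\mu$. If $\mu$ has finite second moment, then
$$\mathbb E\|V_0\|=\mathbb E\|Y_0\|+\pi_0\sum_{r\ge0}\mathbb E\Big[1_{\nu>r}\sum_{i=1}^r\|Y_i\|\Big]\le\mathbb E\|Y_0\|+(A_2+1)\mathbb E\nu^2<\infty.$$

After a kept index $r$, we have $\sum_{i=1}^s(\|Y_{r+i}\|-A_2)^+<s$ for every $s\ge1$. The next $j$ blocks $W$ lie within the next $j$ blocks $Y$, so (6) follows. Every remaining cut is therefore $A$-tame, with $A=\max(A_1,A_2)+1$.

Let $R$ be given by Lemma 3.2. Merge $V_1,V_2,\dots$ in consecutive groups of $R$, keeping the same notation. Now each $V_i$ with $i\ge1$ contains at least $R$ blocks $W$.

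### Step 3: exact additivity

Let $\mathcal V$ be the set of nonempty concatenations of possible values of $V_1$. Let $\mathbb B$ be the ball of radius $R$ about $1$ in $G$. For $v\in\mathcal V$ define the matrix
$$M_v(x,y)=d(x,vy)\qquad(x,y\in\mathbb B).$$
We claim that
$$M_{vv'}(x,z)=\min_{y\in\mathbb B}\big(M_v(x,y)+M_{v'}(y,z)\big). \tag{8}$$

Let $u$ be a possible value of $V_0$. By independence, the decomposition begins with $uvv'$ with positive probability. Apply Lemma 3.2 at the cut $uv$, with $a,b\ge R$ the numbers of $W$-blocks in $v,v'$. It shows that a geodesic from $ux$ to $uvv'z$ meets $uv\mathbb B$. This gives one inequality in (8), and the other is the triangle inequality.

Let $[v]$ be the class of $M_v$ modulo adding a constant to all entries. The entries are integers within $2R$ of $|v|$, so there are finitely many classes. By (8), $[vv']$ depends only on $[v]$ and $[v']$. Hence $[V_1\cdots V_k]$ is a Markov chain on a finite set. Choose $v_*\in\mathcal V$ whose class is recurrent, and say that it consists of $s$ blocks $V$.

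Read $V_1,V_2,\dots$ in groups of $s$ until a group equals $v_*$. Let $U=U'v_*$ be the whole word up to that point, including $V_0$. Run the chain from $[v_*]$ using the subsequent blocks, and cut at each return to $[v_*]$. This defines $B_1,B_2,\dots$. By the strong Markov property they are i.i.d. and independent of $U$.

The waiting time and the return time are stopping times with exponential tails. An i.i.d. sum stopped at such a time $N$ has the form $\sum_i\xi_i1_{N\ge i}$. It inherits a $p$-th moment by Minkowski's inequality, and an exponential moment by Cauchy–Schwarz. This proves assertion 3. Assertion 2 is Lemma 3.2.

Put $\ell(b)=|v_*b|-|v_*|$. Since $[v_*B_i]=[v_*]$, we have $M_{v_*B_i}=M_{v_*}+\ell(B_i)$. By (8) and induction, the word $w=v_*B_1\cdots B_k$ satisfies
$$M_w=M_{v_*}+\ell(B_1)+\dots+\ell(B_k). \tag{9}$$

Let $v$ be a prefix of $B_{k+1}$. By Lemma 3.2, a geodesic from $1$ to $U'wv$ contains a point $U'x$ with $x\in\mathbb B$. By the same lemma, its part from $U'x$ to $U'wv$ meets $U'w\mathbb B$. Hence
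$$|U'wv|=\min_{x,y\in\mathbb B}\big(|U'x|+M_w(x,y)+|y^{-1}v|\big).$$
The same formula holds with $v_*$ in place of $w$, because $UB_{k+1}$ is also a possible beginning of the decomposition. Comparing the two formulas by (9) gives (1). This proves Theorem D. ∎

Write $t=t(B_1)$ and $\ell=\ell(B_1)$. By (1) and the law of large numbers,
$$\lambda=\mathbb E\ell/\mathbb Et.$$
If $\mu$ has finite second moment, define
$$\sigma^2=\mathbb E(\ell-\lambda t)^2/\mathbb Et.$$
Section 6 shows that this is the variance in Theorem A.

*Proof of Corollary E.* Let $\mu$ have finite support. At every stage of the construction, a non-initial block takes each possible value $w$ with probability $\mu(w)$, and its weight $\|w\|$ has an exponential moment.

Let $f(w)$ be polynomially bounded in $\|w\|$. For small $\epsilon>0$, the series $\sum_w\mu'(w)f(w)$ over these values converges normally for complex weights with $|\mu'(g)|\le(1+\epsilon)\mu(g)$. It is therefore holomorphic near $\mu$.

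In particular, the strict inequalities defining $A_1$ and then $A_2$ persist for nearby probability measures $\mu'$ with the same support. Given $A_1$ and $A_2$, all other choices depend only on the support. So the same blocks and the same function $\ell$ serve for $\mu'$. The formulas for $\lambda$ and $\sigma^2$ are thus rational expressions in holomorphic functions, with nonzero denominators. ∎

## 6. Proof of Theorem A

### Part (a)

Put $\Delta_i=\ell(B_i)-\lambda t(B_i)$. These variables are i.i.d. and centered, with variance $\sigma^2\mathbb Et$. For $n\ge t(U)$, let $k=k(n)$ be the number of blocks $B_i$ completed by time $n$. By (1),
$$\Big||Z_n|-\lambda n-\sum_{i\le k}\Delta_i\Big|\le(1+\lambda)\big(\|U\|+\|B_{k+1}\|\big). \tag{10}$$
Almost surely $k/n\to1/\mathbb Et$. The right side is almost surely $o(\sqrt n)$, since $\mathbb E\|B_1\|^2<\infty$. The two limit laws now follow from the theorems of Anscombe and Hartman–Wintner.

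Summing over the starting time of the current block gives
$$\mathbb P\big(n\ge t(U),\ \|B_{k(n)+1}\|>x\big)\le\mathbb E\big[t\,1_{\|B_1\|>x}\big].$$
So the right side of (10) is tight. If $\sigma=0$, all the $\Delta_i$ vanish, and $|Z_n|-\lambda n$ is tight.

If $\mu^{*r}(1)>0$, then $Z_{rn}$ is distributed as another random walk evaluated at an independent binomial time. So for each fixed $j$, the total variation distance between the laws of $Z_{rn}$ and $Z_{r(n+j)}$ tends to zero. Since $\lambda>0$, this rules out tightness. ∎

### A renewal estimate

Assume $\sigma>0$. Then the support of $(t,\ell)$ lies on no line through the origin, so it generates a subgroup $\Lambda\le\mathbb Z^2$ of finite index $I$. Put
$$\mathcal G(n,m)=\sum_{k\ge0}\mathbb P\Big(\sum_{i\le k}\big(t(B_i),\ell(B_i)\big)=(n,m)\Big).$$
Since $t\ge1$, we have $\sum_m\mathcal G(n,m)\le1$.

We use the following form of the lattice local limit theorem [BR, Theorem 22.1]. Let $\Xi_k$ be a planar random walk whose step has an atom at $0$, mean $\mathbf v$, and a finite moment of order $p\in\{2,3\}$. Suppose that its support generates a lattice of covolume $I$. Let $\Gamma_s$ be the centered Gaussian density with $s$ times the covariance of a step. Then, at all lattice points $x$,
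$$\big|\mathbb P(\Xi_k=x)-I\,\Gamma_k(x-k\mathbf v)\big|\le\epsilon_k\big(\sqrt k+|x-k\mathbf v|\big)^{-p}. \tag{11}$$
Here $\epsilon_k\to0$ if $p=2$. If $p=3$, then $\epsilon_k$ is bounded, the first Edgeworth term having been absorbed into the error.

**Lemma 6.1.** As a function of $m$, the difference
$$\mathcal G(n,m)-\frac I{\mathbb Et}1_\Lambda(n,m)\varphi_n(m)$$
has supremum norm $o(n^{-1/2})$. Under a third moment it has $\ell^1$ norm $O(n^{-1/2})$.

*Proof.* Both terms vanish off $\Lambda$, so let $(n,m)\in\Lambda$. Let the step of $\Xi$ be $0$ with probability $1/2$, and a copy of $(t,\ell)$ otherwise. Then $\mathcal G=\frac12\sum_k\mathbb P(\Xi_k=\cdot)$.

Use the area-preserving coordinates $(n,y)$, where $y=m-\lambda n$. The mean step is $(a,0)$ with $a=\mathbb Et/2$, and the second coordinate of a step has variance $a\sigma^2$. Put
$$r=n/a,\qquad z_s=(n-sa,\,y),\qquad \omega_k=\sqrt n+|z_k|.$$
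We have $|k-r|\le|z_k|/a$. So for large $n$, for $k\ge1$, and for $s$ between $k$ and $r$, we have $\sqrt s+|z_k|\ge c\,\omega_k$.

By Gaussian scaling,
$$|\partial_s\Gamma_s(z)|\le\frac C{(\sqrt s+|z|)^{4}},\qquad |\nabla\Gamma_s(z)|\le\frac C{(\sqrt s+|z|)^{3}},\qquad \Gamma_s(z)\le\frac{Cs}{(\sqrt s+|z|)^{4}}.$$
Hence each of the following is $O(\omega_k^{-3})$:

- $\Gamma_k(z_k)-\Gamma_r(z_k)$, for $k\ge1$;
- $\Gamma_r(z_k)-\int_k^{k+1}\Gamma_r(z_s)\,ds$, for $k\in\mathbb Z$;
- $\Gamma_r(z_k)$, for $k\le0$, since then $|z_k|\ge n$.

Also $\int_{\mathbb R}\Gamma_r(z_s)\,ds=\varphi_n(m)/a$. With (11), the difference in the lemma is therefore at most
$$C\sum_{k\in\mathbb Z}\omega_k^{-3}+C\sum_{k\ge1}\epsilon_k\omega_k^{-p}$$
in absolute value.

The first sum is $O((\sqrt n+|y|)^{-2})$. This has supremum $O(1/n)$, and its sum over $m$ is $O(n^{-1/2})$. For $p=3$ the second sum obeys the same bound. For $p=2$, its terms with $k\le r/2$ contribute $O(1/n)$, and the others contribute $o(n^{-1/2})$, uniformly in $m$. ∎

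### Parts (b) and (c)

For words $u,v$, with $v$ possibly empty, put
$$\pi(u,v)=\mathbb P(U=u)\,\mathbb P(v\text{ is a proper prefix of }B_1).$$
By (1) and independence,
$$\mathbb P\big(|Z_n|=m,\ t(U)\le n\big)=\sum_{u,v}\pi(u,v)\,\mathcal G\big(n-t(uv),\,m-|uv|\big). \tag{12}$$
By Theorem D,
$$\sum_{u,v}\pi(u,v)=\mathbb Et,\qquad \sum_{u,v}\pi(u,v)\|uv\|\le\mathbb Et\,\mathbb E\|U\|+\mathbb E\|B_1\|^2<\infty. \tag{13}$$
Define
$$\chi(n,m)=\frac I{\mathbb Et}\sum_{u,v}\pi(u,v)\,1_\Lambda\big(n-t(uv),\,m-|uv|\big).$$
This function has period $I$ in each variable.

We have $\mathbb P(t(U)>n)=O(1/n)$. By (13), the pairs with $\|uv\|>n/2$ have total weight $O(1/n)$. They contribute $O(1/n)$ in $\ell^1$ norm both to (12) and to $\chi\varphi_n$.

Apply Lemma 6.1 to the other pairs. By the mean value theorem, replacing $\varphi_{n-t(uv)}(m-|uv|)$ by $\varphi_n(m)$ costs $O(\|uv\|/n)$ in supremum norm and $O(\|uv\|/\sqrt n)$ in $\ell^1$ norm. Summing with (13) proves the estimate in (b) and the first estimate in (c).

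Let $\bar\chi(n)$ be the mean of $\chi(n,\cdot)$ over a period. The estimate in (b) gives
$$\mathbb P\big(\big||Z_n|-\lambda n\big|\le\sigma\sqrt n\big)=\bar\chi(n)\big(\Phi(1)-\Phi(-1)\big)+o(1).$$
By (a), $\bar\chi(n)\to1$. Being periodic, $\bar\chi$ is identically $1$.

So the partial sums of $\chi(n,\cdot)-1$ are bounded. Summation by parts gives, uniformly in $x$,
$$\sum_{m\le x}\chi(n,m)\varphi_n(m)=\int_{-\infty}^x\varphi_n+O(n^{-1/2}).$$
The Berry–Esseen bound follows. ∎

## 7. Proof of Theorem C

### Part (a)

The Cayley graph is locally finite, so geodesics from $1$ to $Z_n$ subconverge to a ray $\gamma$. By Theorem D, this ray passes within $R$ of every $UB_1\cdots B_k$. Since $\mathbb E\|B_1\|^p<\infty$, Borel–Cantelli gives
$$d(Z_n,\gamma)\le R+\|B_{k(n)+1}\|=o(n^{1/p}).\qquad∎$$

### Part (b): a geometric estimate

We use only the blocks $W_i$ of Section 2. The estimate (15) below is a version of the one in [C1, §8], and we give a direct proof.

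Fix a marking, and take $o$ to be one of its base curves. For an essential subsurface $Y$, let $d_Y(g,g')$ be the subsurface projection distance between the translates of the marking by $g$ and $g'$. We use two results of Masur–Minsky [MM2, Theorems 3.1 and 6.12].

- There is $M$ such that, if $Y$ is proper and $d_Y(g,g')>M$, then every geodesic $[go,g'o]$ passes within $M$ of each essential boundary curve of $Y$.
- For each sufficiently large threshold $s$, the distance $d(g,g')$ equals $\sum_Yd_Y(g,g')1_{d_Y(g,g')\ge s}$, up to multiplicative and additive constants.

In Section 2, choose $L$ so large that also $L/3-1-4\delta>2M$.

For $w\in[u,x]$ we have $(u,w)_o\ge(u,x)_o$. So (2) gives $h(w)\ge\min(h(u),h(x))-2\delta$. Exchanging $o$ and $x_N$ gives $h(w)\le\max(h(u),h(x))+2\delta$.

Take a word geodesic from $1$ to $P_N$, with the notation of Section 3. By the preceding paragraph and (4), the geodesics $[q_io,x_i]$ and $[q_{i+1}o,x_{i+1}]$ are more than $2M$ apart. So for each proper $Y$, one of $d_Y(q_i,P_i)$ and $d_Y(q_{i+1},P_{i+1})$ is at most $M$. In either case,
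$$d_Y(q_i,P_i)\le d_Y(q_i,q_{i+1})+d_Y(P_i,P_{i+1})+C.$$
For the whole surface the same inequality follows from Lemma 3.1. Apply the distance formula with threshold $3s$ on the left and $s$ on the right, for large $s\ge C$. Since $|W_i|\ge1$, we obtain
$$D_i\le C_0\big(\tau_{i+1}-\tau_i+|W_i|\big)\qquad(0\le i<N). \tag{14}$$

Redefine $\tau_N=|P_N|$ and $q_N=P_N$. Then (14) still holds, and $D_0=D_N=0$. As the path is a geodesic,
$$\tau_j-\tau_i\le D_i+D_j+\sum_{i\le l<j}|W_l|.$$

Fix $k$. Let $E_r$ and $F_r$ be the sums of $D_l$ and of $|W_l|$ over $l\in[k-r,k+r]\cap[0,N]$. Summing (14) gives
$$E_{r-1}\le C_0(E_r-E_{r-1})+2C_0F_r\qquad(r\ge1).$$
With $\theta=C_0/(C_0+1)$, this implies $E_{r-1}\le\theta E_r+2F_r$. Iterating, as in the usual hole-filling argument, gives $D_k\le C\sum_l\theta^{|l-k|}|W_l|$.

Let $\gamma$ be a subsequential limit of these geodesics as $N\to\infty$. Let $r(i,j)$ be the number of cut times strictly between $i$ and $j$. For every cut time $T$ we have shown that
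$$d(Z_T,\gamma)\le C\sum_{i\ge1}\theta^{r(T,i)}|g_i|. \tag{15}$$

### Part (b): the probabilistic estimate

For $i<j$,
$$\mathbb P\big(r(i,j)<c(j-i)\mid g_i,g_j\big)\le Ce^{-c(j-i)}. \tag{16}$$
Indeed, the number of Schottky slots strictly between $i$ and $j$ is binomial and independent of $(g_i,g_j)$. Apply Lemma 2.1 to the corresponding rounds. Given the $w_l$, each possible value of $(g_i,g_j)$ has probability at least $(\#S)^{-2}$, so the extra conditioning costs only a constant factor.

Put $\beta=1/(2p)$. Fix $0<\epsilon<\min(1/20,\beta/10)$ and $\eta>0$, and let $J_n=[n-n^\epsilon,n+n^\epsilon]$. We claim that almost surely, for all large $n$:

1. $|g_n|\le n^{2\beta}$;
2. at most two indices $i\in J_n$ have $|g_i|>i^{4\beta/5}$;
3. $r(n,j)\ge c(j-n)$ whenever $j-n\ge n^{\epsilon/2}$;
4. if $j>n$ and $\min(|g_n|,|g_j|)>\eta n^\beta$, then $\theta^{r(n,j)/2}\max(|g_n|,|g_j|)\le\eta n^\beta$.

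All four follow from Borel–Cantelli. Item 1 uses the $p$-th moment. Item 2 fails with probability $O(n^{3\epsilon-6/5})$. Item 3 uses (16).

For item 4, let $g,g'$ be independent with law $\mu$. For $s>0$,
$$\sum_{n\ge1}\mathbb P\big(\min(|g|,s|g'|)>\eta n^\beta\big)\le\eta^{-2p}\,\mathbb E\min(|g|,s|g'|)^{2p}\le\eta^{-2p}s^p(\mathbb E|g|^p)^2.$$
Fix $l=j-n$ and split according to whether $r(n,j)<cl$. By (16) and this inequality, the failure probabilities summed over $n$ are $O(e^{-cl}+\theta^{clp/2})$. This is summable in $l$, which proves the claim.

Now let $n$ be large. Call $i\in J_n$ *big* if $|g_i|>\eta n^\beta$. By item 2, there are at most two big indices, and the other steps in $J_n$ have total length at most $3\eta n^\beta$. By items 1 and 3, if $|T-n|\le n^\epsilon/2$, the steps outside $J_n$ contribute $o(1)$ to (15).

We choose such a cut time $T$ as follows.

- If $(n,n+n^\epsilon/2]$ contains no big index, take the first cut after $n+n^\epsilon/4$. By items 1 and 3, the big indices contribute $o(1)$ to (15).
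- Otherwise, if $[n-n^\epsilon/2,n]$ contains no big index, take the first cut after $n-n^\epsilon/4$. The same bound holds.
- Otherwise there are exactly two big indices $i\le n<j$, both within $n^\epsilon/2$ of $n$. Item 4 at $i$ gives $\theta^{r(i,j)/2}\max(|g_i|,|g_j|)\le\eta n^\beta$, and in particular $r(i,j)\ge1$. Take a median cut $T$ strictly between $i$ and $j$. Then $r(T,i)$ and $r(T,j)$ are at least $r(i,j)/2-1$, so the big indices contribute at most $C\eta n^\beta$.

In each case no big step separates $Z_T$ from $Z_n$, so $d(Z_n,Z_T)\le3\eta n^\beta$. By (15), $d(Z_n,\gamma)\le C\eta n^\beta$ for all large $n$, with $C$ independent of $\eta$. Let $\eta\to0$ along a sequence. ∎
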